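# On Manin's conjecture for the blowup of $\mathbb P^n$ at $n+3$ points and its small modifications

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Manin's conjecture [FMT, B-M], with the constant supplied by Peyre [Pe1], predicts the number of rational points of bounded anticanonical height on a Fano or almost Fano variety. A basic test case is the blowup of $\mathbb P^n_{\mathbb Q}$ at $r$ rational points in linearly general position. For $r\le n+1$ this variety is toric, and the conjecture is a theorem of Batyrev and Tschinkel [B-T]. For $r=n+2$, de la Bretèche treated $n=2$ in [Br1] and $n=3$, the Segre cubic, in [Br2].

The value $r=n+3$ is the first for which the varieties have moduli. It is also the last for which the Cox ring is finitely generated in every dimension [Muk, C-T]. When $n=2$ it gives the split quartic del Pezzo surfaces. For these, Browning and Sofos [B-S] found the order of magnitude of the counting function. Das, Lehmann, Tanimoto and Tosteson [DLTT] proved an asymptotic formula over $\mathbb F_q(t)$, for large $q$ and a slightly shrunken cone of curve classes (see also the survey [Tan]). We know of no asymptotic formula over a number field for $r=n+3$ and $n\ge3$. In this paper we prove the conjecture over $\mathbb Q$ for all these varieties and all their smooth projective small modifications.

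We begin with some notation. Fix $n\ge 3$. Let $X$ be a smooth projective variety over $\mathbb Q$ which is isomorphic in codimension one to the blowup of $\mathbb P^n_{\mathbb Q}$ at $n+3$ rational points in linearly general position. Its Picard number is $\rho=n+4$. By Castravet and Tevelev [C-T], the Cox ring of $X$ is generated by the equations of $2^{n+2}$ prime divisors, each the only member of its linear system. Let $U\subset X$ be the complement of these divisors.

Put $N=\operatorname{Hom}(\operatorname{Pic}X,\mathbb R)$, with the Lebesgue measure normalized by $\operatorname{Hom}(\operatorname{Pic}X,\mathbb Z)$. For $y\in N$ write $\deg y=y\cdot(-K_X)$. Let $\mathcal C\subset N$ be the cone dual to the effective cone. An adelic metric on $-K_X$ defines a height $H$ on $X(\mathbb Q)$ and measures $\omega_v$ on the spaces $X(\mathbb Q_v)$. Following [Pe1], put
$$\alpha(X)=\frac1{(\rho-1)!}\int_{\mathcal C}e^{-\deg y}\,dy,\qquad \tau=\omega_\infty\times\prod_p(1-p^{-1})^\rho\,\omega_p. \tag{1.1}$$
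Peyre's constant is $\alpha(X)\,\tau(X(\mathbb A_{\mathbb Q}))$. Our main theorem gives the predicted formula together with equidistribution.

**Theorem 1.2.** *For every adelic metric on $-K_X$ and every Borel set $A\subset X(\mathbb A_{\mathbb Q})$ with $\tau(\partial A)=0$,*
$$\#\{x\in U(\mathbb Q)\cap A : H(x)\le B\}=\big(\alpha(X)\tau(A)+o(1)\big)\,B(\log B)^{n+3}\qquad(B\to\infty).$$

No thin set is removed, and $-K_X$ need not be nef. For $n=3$, the blowup is a small resolution of the double cover of $\mathbb P^3$ branched along a Kummer quartic. So the theorem counts rational points on these quartic double solids. For even $n$, one of the models is a Fano manifold [A-C], and we obtain the following.

**Corollary 1.3.** *Let $m\ge2$, and let $G$ be the variety of $(m-1)$-planes in a smooth complete intersection of two quadrics in $\mathbb P^{2m+2}_{\mathbb Q}$. Assume that the Galois group acts trivially on $\operatorname{Pic}(G_{\overline{\mathbb Q}})$. Then the conjecture of Manin and Peyre holds on a dense open subset of the Fano manifold $G$.*

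Adelic metrics on a basis of $\operatorname{Pic}X$ define a logarithmic multiheight $h:X(\mathbb Q)\to N$, as in [Pe2]. The main step towards Theorem 1.2 is an upper bound with no logarithmic loss.

**Theorem 1.4.** *Let $\Pi\subset N$ be bounded. Then, uniformly for all $y\in N$,*
$$\#\{x\in U(\mathbb Q): h(x)\in y+\Pi\}\ll e^{\deg y}.$$

The proofs use the fact that $X$ is, in many ways, isomorphic in codimension one to a blowup of $(\mathbb P^1)^n$ at four points. Once the four exceptional coordinates are fixed, the remaining coordinates run through $n$ plane lattices. The idea of choosing the contraction according to $y$, and of fibering over the exceptional coordinates, comes from [DLTT], where it is applied to surfaces over $\mathbb F_q(t)$.

In higher dimension there is a new difficulty. The models differ by flips and flops, which change heights by unbounded amounts, and on $X$ the four coordinates need not be coprime. We resolve this in Lemma 2.6 by extending the lattices across the flipped loci.

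Section two describes the universal torsor of $X$. Section three proves Theorem 1.4. Section four proves Theorem 1.2 and its corollary.

## 2. The universal torsor

In this section we introduce coordinates on the universal torsor and construct the modules from which our lattices arise.

A *marking* of $X$ is an isomorphism in codimension one, over $\mathbb Q$, between $X$ and the blowup of $(\mathbb P^1)^n$ at four rational points $P_1,\dots,P_4$. We require that the four points have distinct images in each factor, and that the $n$ resulting cross ratios be distinct. A marking gives a basis $H_1,\dots,H_n,E_1,\dots,E_4$ of $\operatorname{Pic}X$, where $H_j$ comes from the $j$-th factor and $E_i$ is the exceptional divisor over $P_i$. Put $F_j=2H_j-\sum_iE_i$. Then
$$-K_X=\sum_{j=1}^nF_j+\sum_{i=1}^4E_i. \tag{2.1}$$
The next lemma uses the classical Cremona action (see [Muk]). Its analogue for surfaces appears in [DLTT].

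**Lemma 2.2.** *There is a finite set of markings such that, for each $y\in N$, one of them satisfies $y\cdot F_j\ge0$ for all $j$.*

*Proof.* Let $e_1,\dots,e_n$ be the standard basis of $\mathbb Z^n$, and put $e_0=-\sum_j e_j$. Consider the blowup of $\mathbb P^n$ at the coordinate points, and the blowup of $(\mathbb P^1)^n$ at $P_1=(0,\dots,0)$ and $P_2=(\infty,\dots,\infty)$. Both are toric with rays $\pm e_0,\dots,\pm e_n$, so they are isomorphic in codimension one. The two remaining points lie in the torus, and we may take them to be $P_3=(1,\dots,1)$ and $P_4=(c_1,\dots,c_n)$. General position means that $0,1,c_1,\dots,c_n$ are distinct. So a marking exists. Every marking can be put in this form.

The involution $(x_1,\dots,x_n)\mapsto(1/x_1,x_2/x_1,\dots,x_n/x_1)$ interchanges $e_0$ and $e_1$ and fixes the other $e_j$. It preserves the condition on the $c_j$. So it produces a new marking, with
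$$E_1'=H_1-E_2,\quad E_2'=H_1-E_1,\quad E_3'=E_3,\quad E_4'=E_4,$$
$$H_1'=H_1,\qquad H_j'=H_j+H_1-E_1-E_2\quad(j>1).$$
Hence $F_1'=E_1+E_2-E_3-E_4$, and $F_j'=F_j$ for $j>1$. If we first number the points so that $y\cdot(E_1+E_2)\ge y\cdot(E_3+E_4)$, then $y\cdot F_1'\ge0$. Do this for each factor in turn. Only finitely many markings arise. $\square$

The $F_j$ and $E_i$ form a basis of $\operatorname{Pic}X\otimes\mathbb R$. So (2.1) and Lemma 2.2 show that $\deg y>0$ for every nonzero $y\in\mathcal C$. For any marking, $E_i$ is a prime divisor with $h^0(E_i)=1$, so its equation is one of the generators of the Cox ring. In particular $E_i$ does not meet $U$.

Next we recall how heights and measures lift to the torsor [Sal, Pe2]. Let $T=\operatorname{Hom}(\operatorname{Pic}X,\mathbb G_m)$, let $\pi:\mathcal T\to X$ be the universal $T$-torsor, and let $R=\mathcal O(\mathcal T)$ be the Cox ring. Then $\mathcal T$ is open in $\mathcal X=\operatorname{Spec}R$, and its complement has codimension at least two [ADHL, §1.6].

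Adelic metrics on a basis of $\operatorname{Pic}X$ amount to continuous proper maps $\varphi_v:\mathcal T(\mathbb Q_v)\to N$ with
$$\varphi_v(gz)=\varphi_v(z)+\log|g|_v\qquad(g\in T(\mathbb Q_v)),$$
which come from an integral model for almost all $v$. We have $h(\pi z)=\sum_v\varphi_v(z)$ for $z\in\mathcal T(\mathbb Q)$. A change of metrics alters $h$ by a bounded function. We choose them so that each $\varphi_p$ takes values in $\log p\cdot\operatorname{Hom}(\operatorname{Pic}X,\mathbb Z)$.

The set $K_p=\varphi_p^{-1}(0)$ is then compact and open, and it is a $T(\mathbb Z_p)$-torsor over $X(\mathbb Q_p)$. Each $x\in X(\mathbb Q)$ has exactly $2^\rho$ lifts $z\in\mathcal T(\mathbb Q)$ which lie in every $K_p$. We call them its *primitive lifts*. They satisfy $\varphi_\infty(z)=h(x)$.

Now fix a marking. Let $t_i\in R$ be an equation of $E_i$, and let $s_j=(s_{j0},s_{j1})\in R^2$ be the homogeneous coordinates of the $j$-th factor. After multiplying them by an integer, we may assume that they are integral on every $K_p$. The torus $T$ scales $t_1,\dots,t_4,s_1,\dots,s_n$ independently. Put $\Delta=\Delta(t)=t_1t_2t_3t_4$.

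Let $\ell_{ij}$ be a primitive integral linear form vanishing at the $j$-th coordinate of $P_i$. Put $u_{ij}=\ell_{ij}(s_j)/t_i$, and put $v_{ij}=\ell_{kj}(s_j)$ for some fixed $k\ne i$. The homogeneous elements of $R$ are the quotients $f(s)/\prod t_i^{m_i}$, where $m_i\in\mathbb Z$ and the multihomogeneous form $f$ has order at least $m_i$ at $P_i$. Therefore
$$R=\bigcap_{i=1}^4R_i,\qquad R_i=\mathbb Q\big[t_i,\ t_k^{\pm1}\ (k\ne i),\ u_{ij},v_{ij}\ (1\le j\le n)\big]. \tag{2.3}$$
The open set $\mathcal X_i=\{t_k\neq0\text{ for }k\ne i\}$ of $\mathcal X$ is $\operatorname{Spec}R_i\cong\mathbb A^1\times\mathbb G_m^3\times\mathbb A^{2n}$. These four open sets contain all points of codimension one. The open set $\{\Delta\ne0\}$ is $\mathbb G_m^4\times\mathbb A^{2n}$, and we write its points as $(t,s)$.

By (2.3), the form
$$\omega=\Delta^{-n}\,dt_1\cdots dt_4\prod_jds_{j0}\,ds_{j1} \tag{2.4}$$
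has no zeros or poles on $\mathcal T$. Its weight is $-K_X$. Together with the $\varphi_v$, it defines an adelic metric on $-K_X$ with $H=e^{\deg h}$. Another marking changes $\omega$ by a rational factor, which affects neither $H$ nor $\tau$. We use this metric until the last step of the proof of Theorem 4.6.

Write $\operatorname{vol}$ for the measure $|\omega|_v$. The measure $\omega_v$ is the quotient of $e^{-\deg\varphi_v}|\omega|_v$ by the Haar measure $\prod dg_k/|g_k|_v$ of $T(\mathbb Q_v)$. So for measurable $A_v\subset X(\mathbb Q_v)$ and $\Pi\subset N$,
$$\begin{aligned}\operatorname{vol}(K_p\cap\pi^{-1}A_p)&=(1-p^{-1})^\rho\,\omega_p(A_p),\\ \operatorname{vol}(\varphi_\infty^{-1}\Pi\cap\pi^{-1}A_\infty)&=2^\rho\,\omega_\infty(A_\infty)\int_\Pi e^{\deg y}\,dy.\end{aligned} \tag{2.5}$$

For two vectors $m,m'$ with two components, put $[m,m']=\det(m,m')/\Delta$. Define the $R$-module
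$$M_j=\{m\in R^2:\ \ell_{ij}(m)\in t_iR\ \text{ for }i=1,\dots,4\}.$$
It contains $s_j$. Choose generators $m_{j1}=s_j,m_{j2},\dots,m_{jr}$ of $M_j$.

**Lemma 2.6.** (i) *The formula*
$$\Phi(z,a)=\Big(t(z),\ \big(s_j(z)+\textstyle\sum_ea_{je}m_{je}(z)\big)_{1\le j\le n}\Big)$$
*defines a morphism $\Phi:\mathcal X\times\mathbb A^{nr}\to\mathcal X$ with $\Phi(z,0)=z$.*

(ii) *For $m,m'\in M_j$, the function $[m(\Phi(z,a)),m'(z)]$ is regular on $\mathcal X\times\mathbb A^{nr}$. In particular $[m,m']\in R$.*

(iii) *For each $j$, the functions $[s_j,m_{je}]$, $1\le e\le r$, have no common zero on $\mathcal T$.*

*Proof.* By the definition of $M_j$, the substitution sends $u_{ij}$ and $v_{ij}$ into $R[a]$. So it sends $R_i$ into $R_i[a]$, and (i) follows from (2.3).

In (ii), the form $\ell_{ij}$ sends both $\Phi^*m$ and $m'$ into $t_iR[a]$. So their determinant lies in $t_iR[a]$, and their bracket lies in $R_i[a]$ for every $i$.

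For (iii), associate to a vector $m=(m_0,m_1)$ the vector field $m_0\,\partial/\partial s_{j0}+m_1\,\partial/\partial s_{j1}$. By (2.3), this identifies $M_j$ with the module of derivations of $R$ which kill all the $t_i$ and all the $s_k$ with $k\ne j$. The identification is compatible with localization. The vector $s_j$ corresponds to the generator of a one-parameter subgroup of $T$. Since $T$ acts freely on $\mathcal T$, this field vanishes nowhere on $\mathcal T$.

Thus each point of $\mathcal T$ has an affine neighborhood $V\subset\mathcal T$ whose tangent bundle splits as $\mathcal O_Vs_j\oplus\mathcal N$. A rational vector $m$ with $[s_j,m]=1$ is unique up to adding a multiple of $s_j$. Let $\xi$ be the one whose vector field lies in $\mathcal N$.

We claim that $\xi$ is regular at every point of codimension one. Such a point lies in some $\mathcal X_i$. There $M_j$ is freely generated by $\partial/\partial u_{ij}$ and $\partial/\partial v_{ij}$, and the bracket $[\ ,\ ]$ of the two corresponding vectors is a unit. In this basis $s_j$ has the coordinates $(u_{ij},v_{ij})$, and these do not both vanish at our point. So some regular $m$ satisfies $[s_j,m]=1$ there, and $\xi$ is its projection to $\mathcal N$. This proves the claim.

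Since $V$ is smooth, $\xi$ is regular on all of $V$. Hence $\xi\in M_j\otimes_R\mathcal O(V)$, and (iii) follows from $[s_j,\xi]=1$. $\square$

We spread out $\mathcal T\subset\mathcal X$, the form $\omega$, the vectors $m_{je}$ and the morphism $\Phi$ over an open subset of $\operatorname{Spec}\mathbb Z$. All but finitely many primes $p$ have the following properties:

- $\mathcal T$ is smooth over $\mathbb Z_p$ with gauge form $\omega$, and $K_p=\mathcal T(\mathbb Z_p)$;
- for each $j$, the four forms $\ell_{ij}$ are pairwise independent modulo $p$;
- the descriptions of the $\mathcal X_i$, the divisibilities $t_i\mid\ell_{ij}(m_{je})$, and Lemma 2.6 for the $m_{je}$ hold over $\mathbb Z_p$.

We call such a prime *good* if it also exceeds a suitable constant. The other primes are *bad*.

## 3. The upper bound

In this section we prove Theorem 1.4. For fixed $t$, we cover the possible values of $s$ by products of $n$ plane lattices. We bound the number of products by a volume, so we never need to describe them. A marking is fixed until Theorem 3.7.

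Let $v$ be a place, and let $z\in\mathcal T(\mathbb Q_v)$ satisfy $\Delta\ne0$. Put
$$\Lambda_j(z)=\Big\{\sum_ea_em_{je}(z):\ |a_e|_v\le1\Big\}\subset\mathbb Q_v^2.$$
This set contains $s_j(z)$. It is a $\mathbb Z_p$-lattice if $v=p$, and a symmetric convex body if $v=\infty$. By Lemma 2.6 (ii) and (iii), its Haar measure is $\asymp|\Delta|_v$, uniformly for $z$ in a compact subset of $\mathcal T(\mathbb Q_v)$. We shall compare these sets by Cramer's rule
$$[m,m']\,w=[w,m']\,m-[w,m]\,m'. \tag{3.1}$$
For compact $K\subset\mathcal T(\mathbb Q_v)$ and $t\in(\mathbb Q_v^*)^4$, put
$$\sigma(K,t)=|\Delta(t)|_v^{-n}\operatorname{meas}\{s:(t,s)\in K\}.$$
By (2.4), $\operatorname{vol}K=\int\sigma(K,t)\,dt$.

**Lemma 3.2.** *Fix $t\in(\mathbb Q_p^*)^4$. Let $\nu_p(t)$ be the number of tuples $(\Lambda_1(z),\dots,\Lambda_n(z))$ with $z=(t,s)\in K_p$. Then $\nu_p(t)\le C_p\,\sigma(K_p,t)$, where $C_p$ is independent of $t$ and equals $2$ for good $p$. If $p$ is good and $p^2\nmid\Delta(t)$, then $\nu_p(t)\le1$.*

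*Proof.* Let $p$ be good and $z\in K_p$. Each $\Lambda_j(z)$ is self-dual for $[\ ,\ ]$, so its measure is $|\Delta|_p$. For $a\in\mathbb Z_p^{nr}$, the point $z'=\Phi(z,a)$ lies in $\mathcal X(\mathbb Z_p)$, and its $s$-coordinate is uniformly distributed on $\prod_j\Lambda_j(z)$.

The complement of $\mathcal T$ is cut out by finitely many fixed functions, and one of them, say $f$, is a unit at $z$. The polynomial $a\mapsto f(\Phi(z,a))$ has bounded degree and is nonzero modulo $p$. So $z'\in K_p$ for a proportion $1-O(1/p)\ge1/2$ of all $a$. For these $a$, the self-dual lattices $\Lambda_j(z)$ and $\Lambda_j(z')$ pair integrally by Lemma 2.6 (ii), so they are equal. Thus each tuple is attained on a set of $s$ of measure at least $|\Delta|_p^n/2$. Different tuples give disjoint sets, and the inequality follows.

Suppose also that $p^2\nmid\Delta$. Then $\Lambda_j(z)$ is contained in $\{w\in\mathbb Z_p^2: t_i\mid\ell_{ij}(w)\text{ for all }i\}$ and has the same measure. So it is determined by $t$.

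Now let $p$ be bad. Since $K_p$ is compact and open, there is a $\delta>0$ such that $z'=\Phi(z,a)\in K_p$ whenever $z\in K_p$ and $|a|_p\le\delta$. By Lemma 2.6 (ii),
$$|[m_{je}(z')-m_{je}(z),\,m_{je'}(z)]|_p\ll\delta.$$
If $\delta$ is small, Lemma 2.6 (iii) and (3.1) give $m_{je}(z')-m_{je}(z)\in p\Lambda_j(z)$. Hence $\Lambda_j(z')=\Lambda_j(z)$. So each tuple is attained on a set of measure $\gg|\Delta|_p^n$. $\square$

**Lemma 3.3.** *Let $K\subset\mathcal T(\mathbb R)$ be compact, and let $K'$ be a compact neighborhood of $K$. For every $\theta\in(\mathbb R^*)^4$, the set $\{s:(\theta,s)\in K\}$ is covered by $O(\sigma(K',\theta))$ products of $n$ symmetric convex subsets of $\mathbb R^2$, each of area $O(|\Delta(\theta)|)$.*

*Proof.* Choose $\delta>0$ such that $z'=\Phi(z,a)\in K'$ for $z\in K$ and $|a|\le\delta$. By Lemma 2.6 and (3.1), there is a constant $C$ such that $\Lambda_j(z')\subset C\Lambda_j(z)$ and $\Lambda_j(z)\subset C\Lambda_j(z')$.

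For $z=(\theta,s)\in K$, put $S(z)=\prod_j(s_j+\delta\Lambda_j(z))$. This set lies in the fiber of $K'$ over $\theta$ and has measure $\gg|\Delta(\theta)|^n$. Choose a maximal family of such points $z_\mu$ with the $S(z_\mu)$ disjoint. It has $O(\sigma(K',\theta))$ members. Every $S(z)$ meets some $S(z_\mu)$, and then $s_j\in\Lambda_j(z)\subset C^2\Lambda_j(z_\mu)$ for all $j$. $\square$

For $t\in(\mathbb Z\setminus\{0\})^4$, define $d(t)=(d_1,\dots,d_4)$ by letting $d_i$ be the part of $|t_i|$ composed of the bad primes and of the primes $p$ with $p^2\mid\Delta(t)$. Since $K_p$ is stable under $T(\mathbb Z_p)$, the number $\sigma(K_p,t)$ depends only on the valuations of the $t_i$. So Lemma 3.2 gives $\prod_p\nu_p(t)\le w(d(t))$, where
$$w(d)=\prod_{p\text{ bad or }p\mid\Delta(d)}C_p\,\sigma(K_p,d).$$

The divisor $\Delta=0$ on $\mathcal T$ is reduced. Counting its smooth and singular points modulo $p$ separately, we get
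$$\operatorname{vol}\{z\in K_p:\ p^2\mid\Delta\}=O(p^{-2}). \tag{3.4}$$
For $d=(p^{k_1},\dots,p^{k_4})$, the number $(1-p^{-1})^4\sigma(K_p,d)/\Delta(d)$ is the volume of the part of $K_p$ on which each $t_i$ has valuation $k_i$. Hence, summing over all values $d$ of $d(t)$,
$$\sum_d\frac{w(d)}{\Delta(d)}\ll\prod_{p\text{ good}}\big(1+O(p^{-2})\big)<\infty. \tag{3.5}$$

For $y\in N$, put $a_j=y\cdot H_j$, $b_i=y\cdot E_i$ and $b=\sum_i b_i$. The element $g_y=\exp(y)$ of $T(\mathbb R)$ multiplies $t_i$ by $e^{b_i}$ and $s_j$ by $e^{a_j}$. For $t\in\mathbb Z^4$ we write $\theta=(e^{-b_i}t_i)_i$.

**Lemma 3.6.** *Let $\Pi\subset N$ be bounded, and let $y\cdot F_j\ge0$ for all $j$. The number of $x\in U(\mathbb Q)$ with $h(x)\in y+\Pi$ is $O(e^{\deg y})$. The number of those whose primitive lifts satisfy*
$$\Delta(d(t))>Q\quad\text{or}\quad\min_i|\theta_i|<1/Q$$
*is at most $\epsilon(Q)e^{\deg y}$, where $\epsilon(Q)\to0$ as $Q\to\infty$. Both bounds are uniform in $y$.*

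*Proof.* We use a familiar fact (compare [H-B]). If $\Gamma\subset\mathbb R^2$ is a lattice and $C$ is a symmetric convex body, then the nonzero points of $\Gamma\cap C$ lie on $O(1+\operatorname{area}(C)/\det\Gamma)$ lines through the origin. Indeed, if these points span $\mathbb R^2$, their number is $O(\operatorname{area}(C)/\det\Gamma)$ by Minkowski's second theorem.

Let $K=\varphi_\infty^{-1}(\overline\Pi)$, and choose $K'$ as in Lemma 3.3. A primitive lift $z=(t,s)$ of $x$ has integer coordinates, $\Delta\neq0$, and $g_y^{-1}z\in K$.

Fix $t$. There are at most $w(d(t))$ choices for the lattices $\Lambda_j(z)$ at all primes. Each choice confines $s_j$ to a lattice in $\mathbb Q^2$ of determinant $\asymp|\Delta(t)|$. There are $O(\sigma(K',\theta))$ choices of a product as in Lemma 3.3. Each confines $s_j$ to a symmetric convex body of area
$$O\big(e^{2a_j}|\Delta(\theta)|\big)=O\big(e^{y\cdot F_j}|\Delta(t)|\big).$$
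The point $x$ is determined by the lines spanned by $s_1,\dots,s_n$. Since $y\cdot F_j\ge0$, the contribution of $t$ is
$$\ll w(d(t))\,\sigma(K',\theta)\prod_je^{y\cdot F_j}.$$

Divide $(\mathbb R^*)^4$ into the dyadic sets $D=\{2^{r_i}\le|\theta_i|<2^{r_i+1}\}$. The number of $t$ with $\theta\in D$ and $d(t)=d$ is $O(e^b\operatorname{meas}(D)/\Delta(d))$, because $t_i$ is a nonzero multiple of $d_i$. Let $K''$ be the compact set obtained from $K'$ by scaling the $t_i$ by all factors with absolute value in $[1/2,2]$. Then
$$\operatorname{meas}(D)\,\sup_{\theta\in D}\sigma(K',\theta)\ll\operatorname{vol}(K''\cap\{t\in D\}).$$
By (2.1), the total is
$$\ll e^{\deg y}\sum_d\frac{w(d)}{\Delta(d)}\sum_D\operatorname{vol}(K''\cap\{t\in D\}).$$
The first series converges by (3.5), and the second has sum $\operatorname{vol}K''$. Neither depends on $y$. Under the additional condition of the lemma, one of the two is replaced by a tail. $\square$

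**Theorem 3.7.** *Let $\Pi\subset N$ be bounded. Then, uniformly for all $y\in N$,*
$$\#\{x\in U(\mathbb Q): h(x)\in y+\Pi\}\ll e^{\deg y}.$$

*Proof.* Apply Lemma 3.6 to each of the finitely many markings of Lemma 2.2. $\square$

## 4. The asymptotic formula

In this section we first count points whose multiheight stays away from finitely many hyperplanes. Theorem 3.7 then disposes of the remaining points.

Fix a marking, a norm on $N$, and $\eta>0$. Until Theorem 4.6, we let $|y|\to\infty$ subject to
$$y\cdot F_j\ge\eta|y|,\qquad y\cdot E_i\ge\eta|y|,\qquad y\cdot(H_j-E_i)\ge\eta|y| \tag{4.1}$$
for all $i$ and $j$. Put $W=e^{\eta|y|/4}$.

Let $Q$ exceed all the bad primes. A *cell* consists of the following data:

- a residue class $\mathfrak r\subset\mathbb Z^{4+2n}$ modulo an integer $q$ composed of the primes $p\le Q$, such that for each such $p$ the closure $\mathfrak r_p$ lies in $K_p\cap\{\Delta\ne0\}$ and $|\Delta|_p$ is constant on it;
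- a box $I=I_0\times I_1\times\dots\times I_n\subset\mathbb R^4\times(\mathbb R^2)^n$ of positive volume, with compact closure in $\mathcal T(\mathbb R)\cap\{\Delta\ne0\}$, on which $|\Delta|$ varies by a factor of at most $2$.

Implied constants may depend on $Q$ and on the cell, except in the terms written $O(1/Q)$, $O(p^{-1})$ and $O(p^{-2})$.

Let $t_i^\sharp$ be the part of $|t_i|$ composed of primes greater than $Q$, and put $\Delta^\sharp=\prod t_i^\sharp$. Consider the $t\in\mathbb Z^4$ which lie in the class prescribed by $\mathfrak r$ and have $\theta\in I_0$. Call such a $t$ *admissible* if $\Delta^\sharp$ is squarefree. Summing over the conditions $p^2\mid t_i$ and $p\mid\gcd(t_i,t_k)$ shows that a proportion $1+O(1/Q)+o(1)$ of them are admissible.

For admissible $t$, the lattice
$$\Gamma_j(t)=\{w\in\mathbb Z^2:\ t_i^\sharp\mid\ell_{ij}(w)\text{ for all }i\}$$
has determinant $\Delta^\sharp\asymp e^b$. Call $t$ *regular* if, for every $j$, the second successive minimum of $\Gamma_j(t)$ is at most $e^{a_j}/W$.

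**Lemma 4.2.** *Only $o(e^b)$ admissible $t$ fail to be regular.*

*Proof.* Suppose the condition fails for $j$. By Minkowski's second theorem, $\Gamma_j(t)$ contains a vector $w\ne0$ with $|w|\ll We^{b-a_j}$.

Assume that $\ell_{ij}(w)=0$ for some $i$. The four forms are pairwise independent modulo every $p>Q$, so $\prod_{k\ne i}t_k^\sharp$ divides $w$. Hence $|w|\gg e^{b-b_i}$. This gives $e^{a_j-b_i}\ll W$, contrary to (4.1).

So each $t_i^\sharp$ divides the nonzero integer $\ell_{ij}(w)$. The ratios $t_i/t_i^\sharp$ are bounded. By the divisor bound, $w$ determines $t$ up to $e^{o(|y|)}$ possibilities. The number of such $t$ is therefore
$$\ll W^2e^{2b-2a_j+o(|y|)}=e^b\,W^2e^{-y\cdot F_j+o(|y|)}=o(e^b).\qquad\square$$

**Lemma 4.3.** *Consider the primitive lifts $z\in\mathfrak r$ of points of $U(\mathbb Q)$ such that $g_y^{-1}z\in I$ and $\Delta^\sharp$ is squarefree. Their number is*
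$$\big(1+O(1/Q)+o(1)\big)\,e^{\deg y}\operatorname{vol}(I)\prod_{p\le Q}\operatorname{vol}(\mathfrak r_p). \tag{4.4}$$

*Proof.* Each such lift has $t$ admissible and $s_j\in\Gamma_j(t)$. By the fact recalled in the proof of Lemma 3.6, each $t$ contributes $O(\prod_je^{y\cdot F_j})$ lifts. So by Lemma 4.2 we may restrict to regular $t$.

Fix a regular $t$. Let $S_j$ be the set of $s_j\in\Gamma_j(t)\cap e^{a_j}I_j$ in the class prescribed by $\mathfrak r$. It is the intersection of $e^{a_j}I_j$ with a coset of $q\Gamma_j(t)$. This lattice has a fundamental domain of diameter $O(e^{a_j}/W)$, so
$$\#S_j=(1+o(1))\,\frac{e^{2a_j}\operatorname{area}(I_j)}{q^2\Delta^\sharp},\qquad \Delta^\sharp=e^b\,|\Delta(\theta)|\prod_{p\le Q}|\Delta|_p.$$
Multiply over $j$ and sum over $t$. By (2.1) and (2.4), the result is (4.4).

It remains to discard the $s\in\prod S_j$ for which $\pi(t,s)\notin U$, or $(t,s)\notin K_p$ for some $p>Q$. We use a form of Ekedahl's sieve [Eke]. Regard the $s_j$ as independent random elements of the $S_j$. Regularity gives two estimates, uniformly in $t$ and $p$.

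(a) For $Q<p\le W^{1/2}$, each class of $\Gamma_j/p\Gamma_j$ has probability $(1+o(1))p^{-2}$.

(b) For $p>W^{1/2}$, a nonzero polynomial of bounded degree on $\prod\Gamma_j/p\Gamma_j$ vanishes with probability $O(W^{-1/2})$. The same holds for a nonzero polynomial over $\mathbb Q$.

Estimate (a) is the count above, applied to $pq\Gamma_j$. For (b), take coordinates in a reduced basis of $\Gamma_j$. Then $S_j$ lies in a box of integer points with sides $\gg W$ and cardinality $O(\#S_j)$, and one argues one coordinate at a time.

By (b), the event $\pi(t,s)\notin U$ has probability $o(1)$.

Next let $p>Q$ divide $t_i$. Then $(u_{ij},v_{ij})$ are coordinates on $\Gamma_j\otimes\mathbb Z_p$. Inside $\mathcal X_i\cap\{t_i=0\}$, the complement of $\mathcal T$ is $T$-stable and proper, so it is the product of $\mathbb G_m^3$ with a proper closed subset of $\mathbb A^{2n}$. Hence $(t,s)\notin K_p$ has probability $O(p^{-1})$ for $p\le W^{1/2}$, and $O(W^{-1/2})$ for larger $p$. There are $O(|y|)$ primes dividing $\Delta$, and the average over $t$ of $\sum_{p\mid\Delta^\sharp}p^{-1}$ is $O(1/Q)+o(1)$. So these primes remove a proportion $O(1/Q)+o(1)$.

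Finally let $p>Q$ and $p\nmid\Delta$. Over $\{\Delta\neq0\}$, the complement of $\mathcal T$ is the product of $\mathbb G_m^4$ with a closed subset of $\mathbb A^{2n}$ of codimension at least two. This subset consists of the loci $s_j=0$ and the cone over a closed set $Z\subset(\mathbb P^1)^n$ of codimension at least two. By (a), each prime $p\le W^{1/2}$ removes a proportion $O(p^{-2})$, and these add up to $O(1/Q)$.

We are left with the primes $p>W^{1/2}$ not dividing $\Delta$. If such a $p$ divides $s_j$, then $s_j/p$ is a nonzero vector of $\Gamma_j$, and $p\le e^{O(|y|)}$. Let $\lambda_1$ be the first minimum of $\Gamma_j$. The number of these $s_j$ is
$$\ll\sum_p\Big(\frac{e^{2a_j}}{p^2\Delta^\sharp}+\frac{e^{a_j}}{p\lambda_1}\Big)\ll\big(W^{-1/2}+W^{-1}\log|y|\big)\,\#S_j=o(\#S_j).$$

So we may assume that no such prime divides any $s_j$. We claim that for any fixed closed $Z\subset(\mathbb P^1)^k$ of codimension at least two, the probability that $(s_1,\dots,s_k)$ reduces into $Z$ modulo some such prime is $o(1)$. For $k=1$ the set $Z$ is empty.

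For $k>1$, choose a nonzero integral form $f$ vanishing on the image of $Z$ in $(\mathbb P^1)^{k-1}$. Let $Z'\subset(\mathbb P^1)^{k-1}$ be the set over which $Z$ contains the whole fiber. It has codimension at least two, so by induction we may ignore reduction into $Z'$. By (b), we may assume that $f(s_1,\dots,s_{k-1})\ne0$. This integer has $O(|y|)$ prime factors, and $p$ must be one of them. For each of them, $s_k$ must lie on one of $O(1)$ lines modulo $p$. By (b), the probability is $O(|y|W^{-1/2})=o(1)$. This proves the claim and the lemma. $\square$

Call $A=\prod_vA_v\subset X(\mathbb A_{\mathbb Q})$ *elementary* if $A_\infty$ has a boundary of measure zero, every $A_p$ is compact and open, and $A_p=X(\mathbb Q_p)$ for almost all $p$.

**Lemma 4.5.** *Let $A$ be elementary, and let $\Pi\subset N$ be a cube. Under (4.1),*
$$\#\{x\in U(\mathbb Q)\cap A:\ h(x)\in y+\Pi\}=(\tau(A)+o(1))\int_{y+\Pi}e^{\deg y'}\,dy'.$$

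*Proof.* Put $\Omega_p=K_p\cap\pi^{-1}A_p$ and $\Omega_\infty=\varphi_\infty^{-1}\Pi\cap\pi^{-1}A_\infty$. Consider the $z\in\mathcal T(\mathbb Q)$ over $U$ with $z\in\Omega_p$ for all $p$ and $g_y^{-1}z\in\Omega_\infty$. By (2.5), we must show that their number is
$$\Big(\prod_v\operatorname{vol}\Omega_v+o(1)\Big)e^{\deg y}.$$

Take $Q$ so large that $A_p=X(\mathbb Q_p)$ for $p>Q$. Impose the further conditions
$$|\Delta|_p\ge1/Q\ \ (p\le Q),\qquad p^2\nmid\Delta\ \ (p>Q),\qquad\min_i|\theta_i|\ge1/Q.$$
If one of the first two fails, then $\Delta(d(t))>Q$. So by Lemma 3.6 we lose at most $2^\rho\epsilon(Q)e^{\deg y}$ points.

Let $\Omega_p^Q$, for $p\le Q$, and $\Omega_\infty^Q$ be the sets cut out by the first and third conditions. The former are compact and open in $\mathbb Z_p^{4+2n}$, so they are finite unions of residue classes. The latter is Jordan measurable and relatively compact in $\mathcal T(\mathbb R)\cap\{\Delta\ne0\}$. Approximate it from inside and outside by finite disjoint unions of small boxes. Lemma 4.3 shows that the number of remaining points is
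$$\Big((1+O(1/Q))\operatorname{vol}\Omega_\infty^Q\prod_{p\le Q}\operatorname{vol}\Omega_p^Q+o(1)\Big)e^{\deg y}.$$
As $Q\to\infty$, the product of volumes tends to $\prod_v\operatorname{vol}\Omega_v$, by (3.4) and dominated convergence. $\square$

**Theorem 4.6.** *For every adelic metric on $-K_X$ and every Borel set $A\subset X(\mathbb A_{\mathbb Q})$ with $\tau(\partial A)=0$,*
$$\#\{x\in U(\mathbb Q)\cap A : H(x)\le B\}=\big(\alpha(X)\tau(A)+o(1)\big)\,B(\log B)^{n+3}.$$

*Proof.* First take the metric of section two, and let $A$ be elementary. The height attached to an effective divisor is bounded below off its support. So $h(U(\mathbb Q))$ lies within a bounded distance of $\mathcal C$. Since $\deg$ is positive on $\mathcal C\setminus\{0\}$,
$$\int_{y\in\mathcal C,\ \deg y\le\log B}e^{\deg y}\,dy\sim\alpha(X)\,B(\log B)^{\rho-1}. \tag{4.7}$$

Let $\mathcal F$ be the finite set consisting of the classes of the $2^{n+2}$ divisors and the classes $F_j$ of the markings in Lemma 2.2. Call $y$ *generic* if $|y\cdot D|\ge\eta|y|$ for all $D\in\mathcal F$. The $y$ within a bounded distance of the nongeneric set contribute $O(\eta+o(1))B(\log B)^{\rho-1}$ to (4.7). The same is true when $\mathcal C$ is replaced by a bounded neighborhood. By Theorem 3.7, applied to unit cubes, the rational points with such multiheights obey the same bound.

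Now let $y$ be generic, large, and within a bounded distance of $\mathcal C$. Then $y\cdot D\ge\eta|y|$ for every nonzero effective class $D$. The classes $E_i$ and $H_j-E_i$ are effective, so (4.1) holds for the marking supplied by Lemma 2.2.

Tile $N$ by cubes of side $\kappa\le1$, and apply Lemma 4.5 to the cubes with such centers $y$. On each cube, $H=e^{\deg h}$ varies by a factor $1+O(\kappa)$. Together with (4.7), this shows that the number of points is
$$\big(\alpha(X)\tau(A)+O(\eta+\kappa)+o(1)\big)B(\log B)^{\rho-1}.$$
Letting $\eta$ and $\kappa$ tend to zero proves the formula for elementary $A$.

Every continuous function on the compact space $X(\mathbb A_{\mathbb Q})$ is a uniform limit of linear combinations of indicator functions of elementary sets. So the normalized counting measures converge weakly to $\alpha(X)\tau$. This gives the formula for all $A$ with $\tau(\partial A)=0$.

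Finally, any other adelic metric has height $fH$ and measure $f^{-1}\tau$, for some positive continuous function $f$ on $X(\mathbb A_{\mathbb Q})$. Partition $A$ into finitely many sets with null boundary on which $f$ is nearly constant. The formula for $H$, applied to each of them, gives the formula for $fH$. $\square$

*Proof of Corollary 1.3.* By [A-C], $G_{\mathbb C}$ is a Fano manifold isomorphic in codimension one to the blowup of $\mathbb P^{2m}$ at $2m+3$ points in linearly general position. The resulting map to $\mathbb P^{2m}$ is given by a complete linear system whose class is Galois invariant. So it descends to a map from $G$ to a Severi–Brauer variety over $\mathbb Q$. Each of the $2m+3$ contracted divisors is the only member of its linear system, so it is Galois stable and its image is a rational point. Hence the Severi–Brauer variety is $\mathbb P^{2m}_{\mathbb Q}$, and Theorem 4.6 applies to $X=G$. $\square$

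*Remark 4.8.* Let $L$ be a big class on $X$, with the invariants $a(L)$ and $b(L)$ of [B-M]. Summing the bound of Theorem 3.7 over unit cubes shows that $U$ has $O(B^{a(L)}(\log B)^{b(L)-1})$ rational points of $L$-height at most $B$. The proofs above remain valid for $n=2$, where there are no flips. They give no rate of convergence in Theorem 4.6, because $\eta$ and $Q$ are kept fixed while $B$ tends to infinity.

## References

[A-C] C. Araujo, C. Casagrande, *On the Fano variety of linear spaces contained in two odd-dimensional quadrics*, Geom. Topol. **21** (2017), 3009–3045.

[ADHL] I. Arzhantsev, U. Derenthal, J. Hausen, A. Laface, *Cox rings*, Cambridge Studies in Advanced Mathematics **144**, Cambridge University Press, 2015.

[B-M] V. Batyrev, Yu. Manin, *Sur le nombre des points rationnels de hauteur borné des variétés algébriques*, Math. Ann. **286** (1990), 27–43.

[B-T] V. Batyrev, Yu. Tschinkel, *Manin's conjecture for toric varieties*, J. Algebraic Geom. **7** (1998), 15–53.

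[Br1] R. de la Bretèche, *Nombre de points de hauteur bornée sur les surfaces de del Pezzo de degré 5*, Duke Math. J. **113** (2002), 421–464.

[Br2] R. de la Bretèche, *Répartition des points rationnels sur la cubique de Segre*, Proc. London Math. Soc. **95** (2007), 69–155.

[B-S] T. Browning, E. Sofos, *Counting rational points on quartic del Pezzo surfaces with a rational conic*, Math. Ann. **373** (2019), 977–1016.

[C-T] A.-M. Castravet, J. Tevelev, *Hilbert's 14th problem and Cox rings*, Compos. Math. **142** (2006), 1479–1498.

[DLTT] R. Das, B. Lehmann, S. Tanimoto, P. Tosteson, *Homological stability and Manin's conjecture for rational curves on quartic del Pezzo surfaces*, with an appendix by W. Sawin and M. Shusterman, arXiv:2506.17071.

[Eke] T. Ekedahl, *An infinite version of the Chinese remainder theorem*, Comment. Math. Univ. St. Paul. **40** (1991), 53–59.

[FMT] J. Franke, Yu. Manin, Yu. Tschinkel, *Rational points of bounded height on Fano varieties*, Invent. Math. **95** (1989), 421–435.

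[H-B] D. R. Heath-Brown, *Diophantine approximation with square-free numbers*, Math. Z. **187** (1984), 335–344.

[Muk] S. Mukai, *Geometric realization of T-shaped root systems and counterexamples to Hilbert's fourteenth problem*, in: Algebraic transformation groups and algebraic varieties, Encyclopaedia Math. Sci. **132**, Springer, 2004, 123–129.

[Pe1] E. Peyre, *Hauteurs et mesures de Tamagawa sur les variétés de Fano*, Duke Math. J. **79** (1995), 101–218.

[Pe2] E. Peyre, *Beyond heights: slopes and distribution of rational points*, in: Arakelov geometry and Diophantine applications, Lecture Notes in Math. **2276**, Springer, 2021, 215–279.

[Sal] P. Salberger, *Tamagawa measures on universal torsors and points of bounded height on Fano varieties*, Astérisque **251** (1998), 91–258.

[Tan] S. Tanimoto, *Homological sieve and Manin's conjecture*, arXiv:2605.09896.
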